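# The Garoufalidis–Levine surgery map and the geometry of 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garoufalidis and Levine defined finite type invariants of $\mathbb Z\pi$-homology equivalences to a closed 3-manifold $N$. They bounded these invariants from above by a surjection $\psi_n$ from a space of $\pi$-decorated trivalent graphs. We show that the geometry of $N$ governs whether the bound is sharp.

For spherical $N$, the map $\psi_n$ is an isomorphism in every degree. Our method also proves the conjecture of Kodani and Watanabe. For hyperbolic $N$, all weight systems of surface type come from invariants, $\psi_2$ is an isomorphism, and so is $\psi_n$ when the injectivity radius is large in terms of $n$. For every other $N$, the map $\psi_n$ has a kernel in each even degree $n\ge10$.

## 1. Introduction

### 1.1 The problem

Let $N$ be a closed, connected, oriented 3-manifold and let $\pi=\pi_1N$. A *$\mathbb Z\pi$-homology equivalence* is a degree one map $f:M\to N$ whose lift $\tilde f:\tilde M\to\tilde N$ to the $\pi$-covers is a homology isomorphism. These maps are taken up to diffeomorphism of $M$ and homotopy of $f$.

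Garoufalidis and Levine [GL] study the rational span $\mathcal F(N)$ of those with trivial surgery obstruction. (If $\pi_2N\ne0$, they pass to a quotient on which surgery is well defined.) Call a Y-link $G=G_1\cup\dots\cup G_m\subset M$ *null* if its leaves map to null-homotopic loops in $N$. Let $M_I$ be the result of surgery on the $G_i$ with $i\in I$, and put
$$[M,G]=\sum_{I\subset\{1,\dots,m\}}(-1)^{|I|}M_I .$$
The brackets $[N,G]$ of null Y-links with $m\ge n$ span a subspace $\mathcal F_n$.

A *decorated graph* is a trivalent graph with a cyclic order at each vertex and a label in $\pi$ on each oriented edge. Reversing an edge inverts its label, and labels are taken up to the gauge changes $g_{ij}\mapsto h_i^{-1}g_{ij}h_j$. Thus a decoration is a principal $\pi$-bundle, and each component has a *holonomy group*, a subgroup of $\pi$ up to conjugacy. Let $\mathcal A_n(\pi)$ be the rational span of decorated graphs with $n$ vertices, modulo AS and IHX. It is zero for odd $n$.

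Embed a decorated graph in $N$ as a ribbon graph, and replace each edge by a Hopf-linked pair of leaves. This gives a null Y-link. By [GL, Theorem 2], its bracket defines a surjection
$$\psi_n:\mathcal A_n(\pi)\longrightarrow\mathcal F_n/\mathcal F_{n+1}.$$
The basic question is whether $\psi_n$ is injective.

A *weight system* is a linear map $w:\mathcal A_n(\pi)\to\mathbb R$. It is *integrable* if $w=\lambda\psi_n$ for a linear map $\lambda:\mathcal F(N)\to\mathbb R$ vanishing on $\mathcal F_{n+1}$. Equivalently, $w$ vanishes on $\ker\psi_n$.

The *thickening* $\theta(\Gamma)$ is the signed sum of the $2^n$ oriented ribbon surfaces obtained by keeping or reversing the cyclic order at each vertex [BN]. We regard each term as a surface with a principal $\pi$-bundle, up to isomorphism. Thickening respects AS and IHX. A *surface weight system* is one that factors through $\theta$. Examples are the weight systems of $U(r)$ Chern–Simons theory at an arbitrary flat connection.

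### 1.2 Previous results

For $N=S^3$, all the $\psi_n$ are isomorphisms. This is due to Le [Le]. Kuperberg–Thurston [KT] and Lescop [L1] proved it using Kontsevich's configuration space integrals. There are related universal invariants of boundary links and knots, with localized coefficients [GK, L2].

For spherical $N$, Kodani and Watanabe [KW] assembled the Bott–Cattaneo $\Theta$-invariants [BC] into one invariant $\widehat Z^{\rm odd}_\Theta$, and computed $\dim\mathcal A_2(\pi)$. They conjectured that $\widehat Z^{\rm odd}_\Theta$ has type 2 and detects a certain proper quotient of $\mathcal A_2(\pi)$ [KW, Conjecture 1.7]. They also say that it would be natural to expect the theorem for $S^3$ to extend to general $N$.

The preprint [W] states that every $\psi_n$ is an isomorphism for $N=T^3$. Theorem C shows that this statement is false.

### 1.3 New results

**Theorem A.** *If $N$ is spherical, then $\psi_n$ is an isomorphism for every $n$.*

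So the numbers in [KW, Theorem 3] give the exact dimension of $\mathcal F_2/\mathcal F_3$. For the Poincaré sphere it is 65, where the conjectured lower bound was 56. All three parts of the Kodani–Watanabe conjecture are proved in Corollary 4.3, the second with a normalizing factor $\pm2$.

**Theorem B.** *Let $N$ be hyperbolic.*

1. *Every surface weight system is integrable.*
2. *Every weight system supported on graphs whose holonomy groups are all free is integrable.*
3. *$\psi_2$ is an isomorphism. For each $n$ there is a constant $C(n)$ such that $\psi_n$ is an isomorphism whenever the injectivity radius of $N$ exceeds $C(n)$.*

**Theorem C.** *Let $N$ be neither spherical nor hyperbolic. In every even degree $n\ge10$, some surface weight system is not integrable, so $\psi_n$ is not injective. If $N$ is reducible, this holds in every even degree $n\ge4$.*

**Corollary D.** *All surface weight systems on $N$ are integrable if and only if $N$ is spherical or hyperbolic.*

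We do not decide whether all the $\psi_n$ are injective for a fixed hyperbolic $N$. By Theorem B, any element of the kernel has zero thickening and is a combination of graphs with a non-free holonomy group.

The difficulty in Theorems A and B is that the local system $\mathbb R\pi$ is not acyclic, so there is no closed propagator with these coefficients. We use a propagator that is not closed, as in [BC, CM, CW], and cancel the resulting errors algebraically. Sections 2 and 3 reduce integrability to this algebraic problem. Sections 4 and 5 solve it. Section 6 produces relations from spheres and tori. Tori play a similar role for Vassiliev invariants of links [KL], and the sphere relation resembles the wrapping relation of [GK].

## 2. Configuration space integrals

In Sections 2 and 3, $N$ is spherical or hyperbolic.

### 2.1 Propagators

Put $X_M=(\tilde M\times\tilde M)/\pi$, with the diagonal action. A form on $X_M$ is *antisymmetric* if $\alpha(y,x)=-\alpha(x,y)$. Such a form restricts to zero on the diagonal $\Delta\cong M$. Let $\hat X_M$ be the real blow-up along $\Delta$.

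A framing $\tau$ of $M$ maps $\partial\hat X_M$ to $S^2$ by the direction from $x$ to $y$. Let $\mathrm{vol}_\tau$ be the pullback of the round area form of total mass one. An *angular form* $\sigma$ is an antisymmetric 2-form obtained by extending $\mathrm{vol}_\tau$ over a thin collar and multiplying by a cutoff function. The form $d\sigma$ is smooth on $X_M$ and is Poincaré dual to $\Delta$, up to a universal sign.

Fix a closed, antisymmetric, compactly supported 3-form $\kappa$ on $X_N$ representing the corresponding class in $H_c^3(X_N)$. Let $F:X_M\to X_N$ be induced by $f$. A *propagator* for $(M,f,\tau)$ is an antisymmetric, compactly supported 2-form $\omega$ on $\hat X_M$ such that
$$d\omega=F^*\kappa,\qquad \omega|_{\partial\hat X_M}=\mathrm{vol}_\tau .$$
For a homotopy $(f_t,\tau_t)$, a *family of propagators* is a 2-form on $[0,1]\times\hat X_M$ satisfying the same conditions.

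**Lemma 2.1.** *Propagators exist. Any propagators for the two ends of a homotopy extend to a family.*

*Proof.* The map $F$ is proper and has degree one. It is a homology isomorphism, because $\tilde f\times\tilde f$ is an equivariant one, and $F_*[\Delta_M]=[\Delta_N]$. By Poincaré duality, $F^*\kappa-d\sigma=d\nu$ for a compactly supported form $\nu$ on $X_M$. Antisymmetrize $\nu$. Then $\sigma+\nu$ is a propagator. The same argument produces a family over any homotopy.

Next, $H^2_c(X_M)\cong H_4(X_N;\mathbb R)=0$, because $X_N$ is either $(S^3\times S^3)/\pi$ or homotopy equivalent to $N$. Hence $H^2_c(X_M,\Delta)$ is a quotient of $H^1(\Delta)$, and its antisymmetric part is zero. Two propagators for the same data therefore differ by $d\alpha$, where $\alpha$ is antisymmetric, compactly supported and zero on the boundary. Adding $d((1-t)\alpha_0+t\alpha_1)$ to a family adjusts its two ends. ∎

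If $N$ is spherical, let $u$ be the invariant volume form of mass one on $S^3$, and take $\kappa=u(x)-u(y)$. We also write $u$ for its pullback to $\tilde M$. Call $\omega$ *normalized* if the 2-form
$$\beta(x)=\int_{y\in\tilde M}\omega(x,y)\,u(y)$$
vanishes. For any propagator, Stokes' theorem shows that $d\beta$ is a constant multiple of $u$. Since $u$ is not exact, $d\beta=0$. Therefore
$$\omega-\beta(x)+\beta(y)\tag{2.1}$$
is a normalized propagator. This also works for families, so Lemma 2.1 holds for normalized propagators.

### 2.2 A graph complex

For $1\le i,j\le v$ and $g\in\pi$, take commuting variables $s^g_{ij}$ of degree 2, subject to $s_{ji}^{g^{-1}}=-s_{ij}^g$. Let $\pi^v$ act on them as it acts on the forms $\omega(x_i,gx_j)$. A monomial is a labelled graph with $v$ vertices of arbitrary valence.

Let $\mathcal G_v$ consist of the $\pi^v$-invariant formal sums of monomials of bounded degree, with coefficients in $\Omega^*(\tilde N^v)$. Infinite sums are allowed. We impose the relation that permuting the indices multiplies an element by the sign of the permutation. Put $\mathcal G=\bigoplus_v\mathcal G_v$. The *degree* $|W|$ of $W\in\mathcal G_v$ is its total form degree minus $3v$.

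There are two differentials.

* **Cutting.** Extend the exterior derivative $d$ by $ds^g_{ij}=\kappa(x_i,gx_j)$. The resulting sums of coefficients are locally finite, since $\kappa$ has compact support.
* **Contracting.** For $W\in\mathcal G_v$, form $c(W)$ by differentiating with respect to $s^1_{v-1,v}$, replacing the index $v$ by $v-1$, and restricting coefficients to $x_v=x_{v-1}$. Put $\partial W=(-1)^v\sum_{i<j}c(W_{ij})$. Here $W_{ij}$ is $W$ with $i,j$ relabelled $v-1,v$, including the sign of the relabelling.

The maps $d$ and $\partial$ commute. Also $\partial^2=0$, because contracting two edges in the two possible orders gives opposite signs. So $D=d+(-1)^{|W|}\partial$ has square zero.

Let $C_v(M)$ be the compactified configuration space [AS]. Given a propagator, substitute $\omega(x_i,gx_j)$ for $s^g_{ij}$ (note that $s^1_{ii}=0$), and pull back the coefficients by $\tilde f$. This gives a locally finite, invariant sum on the $\pi^v$-cover of $C_v(M)$, and hence a smooth form on $C_v(M)$. For $|W|=0$, let $Z(W;\omega)$ be its integral, summed over $v$.

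**Proposition 2.2.** *For a family of propagators and $|W|=0$,*
$$Z(W;\omega_1)-Z(W;\omega_0)=\sum_v\int_{[0,1]\times C_v(M)}(DW)_v .$$

*Proof.* Apply Stokes' theorem. On the face where a set $S$ of points collides, choose lifts that collide in $\tilde M$. The framing identifies the open face with a product. One factor is the space of configurations of $S$ in $\mathbb R^3$ modulo translation and scaling, which has dimension $3|S|-4$. The forms $\omega(x_i,x_j)$ with $i,j\in S$ are pulled back from this factor. All other forms are pulled back from the other factor.

For $|S|\ge3$, the integral over the first factor vanishes by Kontsevich's argument [Ko]. Consider the graph formed by the edges inside $S$ with label 1.

* If some vertex has valence at most 1, the form is pulled back from a space of smaller dimension.
* If a vertex $x$ has valence 2, with neighbours $y$ and $z$, then $x\mapsto y+z-x$ preserves the form and reverses the orientation.
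* Otherwise the form has degree at least $3|S|$.

For $S=\{v-1,v\}$, the face is $(-1)^vC_{v-1}(M)\times S^2$, and integration over $S^2$ applies $c$. So the two-point faces contribute $\partial W$. ∎

### 2.3 The element attached to a weight system

Order the half-edges $\{1,\dots,n\}\times\{1,2,3\}$ lexicographically. A *pairing* $P$ is a partition of them into pairs $(a,b)$ with labels $g\in\pi$, where $(a,b,g)=(b,a,g^{-1})$. It defines a decorated graph $\Gamma_P$ and a monomial $s_P$. Let $\epsilon(P)$ be the sign of the permutation listing the half-edges pair by pair. The product $\epsilon(P)s_P$ does not depend on how the pairs are ordered or oriented. Put
$$W_0=\frac1{n!\,6^n}\sum_P\epsilon(P)\,w(\Gamma_P)\,s_P .\tag{2.2}$$
Then $\partial W_0=0$. Indeed, after an edge is contracted, the sum antisymmetrizes the four adjacent half-edges, and this antisymmetrization is the IHX relation.

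An *extension* of $w$ is an element $W=W_0+W_1\in\mathcal G$ of degree zero such that every monomial of $W_1$ has fewer than $n$ vertices of valence at least 3.

## 3. The surgery formula

**Proposition 3.1.** *Suppose that $w$ has an extension $W$ such that $DW$ integrates to zero over every family of propagators (normalized, if $N$ is spherical). Then $w$ is integrable, by an invariant defined on all $\mathbb Z\pi$-homology equivalences to $N$.*

The proof adapts the method of [KT, L1]. Nested neighbourhoods are needed because $W_1$ may have more than $n$ vertices.

Let $G\subset M$ be a null Y-link. Let $J$ exceed the number of vertices of every monomial of $W$. Choose increasing regular neighbourhoods $A_i(s)$ of $G_i$, for $-1\le s\le J+2$, disjoint for different $i$. Homotope $f$ to be constant on each $A_i(J+2)$.

Surgery replaces $A_i(-1)$ by a handlebody $A_i'(-1)$ with the same kernel in the first homology of the boundary. The map $f$ extends by a constant. Write $A_i'(s)$ for the surgered neighbourhoods.

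Choose closed 1-forms $\eta_1,\eta_2,\eta_3$ on $A_i(J+2)$ dual to the leaves. They extend from outside $A_i(-1)$ to closed forms $\eta_a'$ on $A_i'(J+2)$. The union $A_i'\cup-A_i$ is a 3-torus, and the glued forms give an integral basis of its first cohomology. Hence
$$\int_{A_i'(2)}\eta_a'\eta_b'\eta_c'-\int_{A_i(2)}\eta_a\eta_b\eta_c=\pm\varepsilon_{abc},\tag{3.1}$$
with a universal sign.

### 3.1 Framings

Let $h(\tau)=p_1(V,\tau)-3\,\mathrm{sign}\,V$, where $\partial V=M$. We use two facts from [KM]. The homotopy classes of framings with a given spin structure form a $\mathbb Z$-torsor, whose generator is a change inside a ball and alters $h$ by 4. For integral homology spheres, $h\equiv2\pmod4$.

**Lemma 3.2.** *A framing $\tau$ extends from the exterior of the $A_i(-1)$ over each $A_i'(-1)$ so that the resulting framings $\tau_I$ of $M_I$ satisfy $h(\tau_I)=h(\tau)$. This induces a bijection of spin structures.*

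*Proof.* The spin structure on the boundary extends over $A_i'$, because its quadratic form vanishes on the common kernel. Since $\pi_2SO(3)=0$, the framing extends too.

The trace of a null Y-surgery has a metabolic linking matrix, so it has signature zero. The change in $h$ is therefore a relative Pontryagin number, and it depends only on the two framed handlebodies. To compute it, embed $A_i$ in $S^3$, twisting its handles so that the framing extends. Surgery gives a homology sphere, so the change is divisible by 4. A modification in a ball of $A_i'$ makes it zero.

Finally, a spin structure is determined by its restriction to the exterior, and $M$ and $M_I$ have equally many spin structures. ∎

### 3.2 Compatible propagators

Let $B(s)$ range over the lifts of the $A_i(s)$, or of the $A_i'(s)$ in a surgered manifold. A form is *normal in $x$* on a region where $x\in B(s)$ if it equals
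$$\gamma_0(y)+\sum_a\eta_a(x)\gamma_a(y)$$
there. On surgered handlebodies we use $\eta'_a$ in place of $\eta_a$.

**Lemma 3.3.** *There are propagators $\omega_I$ for $(M_I,f_I,\tau_I)$, normalized if $N$ is spherical, with the following properties.*

* **(a)** *$\omega_I$ and $\omega_{I\cup\{i\}}$ agree where neither point lies over $A_i(2)$ or $A'_i(2)$.*
* **(b)** *For $k=2,\dots,J$, the form $\omega_I$ is normal in $x$ where $x\in B(k)$ and $y\notin B(k+1)$.*
* **(c)** *For distinct lifts $B,\bar B$, with leaves $l_a,\bar l_b$ in $\tilde M$, we have on $B(2)\times\bar B(2)$, with a universal sign,*
$$\omega_I=\pm\sum_{a,b}\mathrm{lk}(l_a,\bar l_b)\,\eta_a(x)\eta_b(y).$$

*Proof. Step 1: the manifold $M$.* Start with $\omega=\sigma+\nu$, where $\sigma$ has very thin support. The space $E$ spanned by $1,\eta_1,\eta_2,\eta_3$ represents the cohomology of each $B(s)$. Hodge theory gives continuous operators $\Phi,\Psi$ on $\Omega^*(B(s))$ with
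$$\operatorname{im}\Phi=E,\qquad 1-\Phi=d\Psi+\Psi d,\qquad \Psi|_E=0 .$$

For $k=J,J-1,\dots,0$ in turn, replace $\omega$ by
$$\omega-d\sum_B\chi_B(x)\,\chi_B'(y)\,(\Psi\otimes1)\omega .$$
Here $\Psi$ acts on $B(k+\frac13)$. The function $\chi_B$ is 1 on $B(k)$ and is supported inside $B(k+\frac13)$. The function $\chi'_B$ is 0 on $B(k+\frac23)$ and is 1 outside $B(k+1)$. All choices are equivariant, so compactness of the support in $X_M$ is preserved.

Since $\tilde f$ is constant on $B(J+2)$, we have $(\Psi\otimes1)d\omega=0$. So this step achieves (b) at level $k$. It preserves (b) at higher levels because $\Psi|_E=0$.

Now do the same in the variable $y$. This preserves normality in $x$ on $\{x\in B(k'),\,y\notin B(k'+1)\}$. Indeed, a correction belonging to the same lift $B$ has support disjoint from this region, and a correction belonging to another lift is itself normal in $x$ there. Finally, antisymmetrize.

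On $B(2)\times\bar B(2)$ the result is normal in both variables. So it equals $\sum c_{ab}\,\eta_a(x)\eta_b(y)$, where $c_{ab}=\int_{l_a\times\bar l_b}\omega$. Choose a 2-chain $\Sigma$ in $\tilde M$ bounded by $\bar l_b$. The form $F^*\kappa$ vanishes on $l_a\times\Sigma$, because $\tilde f$ is constant on $l_a$. Stokes' theorem gives $c_{ab}=\pm\, l_a\cdot\Sigma$, which is (c).

*Step 2: surgery.* On pairs that do not lie together in one surgered $B(2)$, define $\omega_I$ by substituting $\eta'$ for $\eta$ in the normal forms at level 0. This also defines $\omega_I$ near $\partial(B(2)\times B(2))$. It preserves the equation $d\omega_I=F_I^*\kappa$, since the $\eta'_a$ are closed.

For a surgered $B$, choose an angular form $\sigma'$ that agrees with $\sigma$ near this boundary. We must extend $\omega_I-\sigma'$ over $B(2)\times B(2)$ as a primitive of $-d\sigma'$. The obstruction lies in
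$$H^3(B\times B,\partial(B\times B))\cong H_3(B\times B)=0 .$$
Choose an antisymmetric extension once for each $i$, and use it for every lift and every $I$ containing $i$. Then (a), (b) and (c) hold.

*Step 3: normalization.* Let $N$ be spherical. The form $u$ vanishes on every $B(J+2)$. By (b), the 2-form $\beta_I$ vanishes on each $B(J)$. By (a), it is independent of $I$ elsewhere. So the operation (2.1) preserves all three properties. ∎

### 3.3 Proof of Proposition 3.1

By Lemma 2.1 and Proposition 2.2, $Z(W;\omega)$ is an invariant of $(M,f,\tau)$. Let $G$ have $m\ge n$ components, and consider
$$\sum_I(-1)^{|I|}Z(W;\omega_I).$$
We drop the primes on surgered handlebodies. By (a), the configurations that miss some $A_i(2)$ cancel in pairs.

Take a remaining configuration at which some monomial has nonzero integrand, and fix $i$. By the choice of $J$, some shell $A_i(k+1)\setminus A_i(k)$ with $2\le k\le J$ contains no vertex. Let $S\neq\emptyset$ be the set of vertices in $A_i(k)$.

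Count degrees in the variables of $S$. The coefficient form has degree 0, each edge inside $S$ has degree at most 2, and each edge leaving $S$ has degree at most 1 by (b). Hence
$$3|S|\le\sum_{x\in S}\mathrm{val}(x).$$
So $S$ contains a vertex of valence at least 3. This holds for every $i$, so the monomial has at least $m$ such vertices.

It follows that the alternating sum vanishes if $m>n$. If $m=n$, only $W_0$ contributes, with one vertex in each $A_i(2)$. Use (c) to expand the edges. The sign $\epsilon(P)$ regroups the 1-forms by vertices, and (3.1) evaluates each vertex. The $n!$ placements of the vertices and the $6^n$ assignments of leaves to half-edges cancel the factor in (2.2).

The result is, up to a sign depending only on $n$, the value of $w$ on the sum of all pairings of leaves weighted by their equivariant linking numbers. If $G$ is the Y-link of a decorated graph $\Gamma$, this is $\pm w(\Gamma)$.

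Finally, average over the framings with $0\le h(\tau)\le3$. There is one for each spin structure. By Lemma 3.2, the average satisfies the same surgery formulas. ∎

## 4. Spherical manifolds

### 4.1 Proof of Theorem A

Now $\pi$ is finite. We work in the subcomplex of $\mathcal G$ whose coefficients are polynomials in the forms $u_i=u(x_i)$. It is spanned by gauge averages of graphs in which some vertices are *marked* by $u$. Cutting an edge deletes it and marks one of its ends. Cutting a loop gives zero.

Define a projection $q$ as follows. First erase each isolated marked vertex, by the rule $W'u_v\mapsto W'/|\pi|$. Then send the graph to zero if it has a vertex of valence at most 1, or a component that is an unmarked cycle.

**Lemma 4.1.** *Over a normalized family, $W$ and $qW$ have the same integral. Moreover, $qD=qDq$.*

*Proof.* An isolated marked vertex integrates to $1/|\pi|$. Integration over an unmarked vertex of valence at most 1, or over an unmarked cycle, gives zero for degree reasons. Integration over a marked univalent vertex gives zero by normalization. This proves the first claim.

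Erasing isolated marked vertices commutes with $D$. It remains to show that $qD$ kills the discarded graphs. An isolated unmarked vertex persists under $D$. An unmarked cycle remains one or acquires a univalent vertex. A univalent vertex persists except in the terms that act on its own edge.

For these last terms, write $W=W'\sum_gs^g_{v-1,v}$, where $W'$ has form degree $p$. Cutting and contracting that edge give
$$(-1)^p\,|\pi|\,W'(u_{v-1}-u_v)+(-1)^pW'.$$
If the vertex $v$ is marked, they give
$$(-1)^p\,|\pi|\,W'u_{v-1}u_v-(-1)^pW'u_{v-1}.$$
The map $q$ kills both expressions. ∎

So $D'=qD$ is a differential on the image of $q$. Let $\mathcal K$ be the span of the graphs in this image that have an unmarked bivalent vertex. The next argument is standard for graph complexes; compare [CW].

**Lemma 4.2.** *$\mathcal K$ is an acyclic subcomplex.*

*Proof.* At an unmarked bivalent vertex, the two contractions cancel and the two cuts are killed by $q$. All other terms retain the vertex. So $\mathcal K$ is a subcomplex.

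A graph in the image of $q$ comes from a unique *core* without unmarked bivalent vertices, by inserting $j\ge0$ such vertices in each edge. Filter by the number of edges of the core. The surviving cuts lower this number, and so do contractions of unsubdivided edges.

In the associated graded complex, an edge with $j\ge1$ inserted vertices has $j+1$ contractions, with alternating signs. So each core edge contributes a complex with basis $e_0,e_1,\dots$ and differential
$$e_{2j}\mapsto\pm e_{2j-1}\quad(j\ge1),\qquad e_0,\ e_{2j-1}\mapsto0 .$$
This is the sum of $\mathbb Re_0$ and an acyclic complex. For a fixed decorated core, $\mathcal K$ consists of the tensor products with at least one acyclic factor, modulo the finite automorphism group of the core. Hence it is acyclic. ∎

Let $w$ be any weight system. Cutting an edge of a trivalent graph leaves an unmarked bivalent vertex, so $D'W_0=q\,dW_0$ is a cocycle in $\mathcal K$. By Lemma 4.2 there is $W_1\in\mathcal K$ of degree zero with $D'(W_0+W_1)=0$.

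For a graph with $\ell$ marks, the quantity $\sum_x(\mathrm{val}(x)-2)+2\ell$ is preserved by $D'$. We may therefore assume that every graph in $W_1$ satisfies
$$\sum_x(\mathrm{val}(x)-2)+2\ell=n,\qquad \sum_x(\mathrm{val}(x)-3)+3\ell=0 .$$
Such a graph has a bivalent vertex. By the second equation, it has a mark or a vertex of valence at least 4. By the first, it then has fewer than $n$ vertices of valence at least 3.

So $W_0+W_1$ is an extension of $w$. By Lemma 4.1 and Proposition 3.1, $w$ is integrable. Since $w$ was arbitrary, $\psi_n$ is injective. ∎

### 4.2 The Kodani–Watanabe conjecture

Let $\bar g$ be the projection of $g\in\pi$ to the augmentation ideal $\operatorname{Ker}\varepsilon\subset\mathbb C\pi$. The invariant of [KW] is
$$\widehat Z_\Theta^{\rm odd}=\frac16\int_{C_2(M)}[\Omega^3]-\frac{h(\tau)}{24}\,[\bar1^3].$$
Here $\Omega$ is a closed $\operatorname{Ker}\varepsilon$-valued 2-form with boundary value $\mathrm{vol}_\tau\bar1$. The invariant takes values in $\mathscr A_\Theta^{\rm odd}(\operatorname{Ker}\varepsilon)$, the part of $(\mathrm{Sym}^3\operatorname{Ker}\varepsilon)_{\pi\times\pi}$ fixed by inversion.

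By [KW, Proposition 1.8], theta graphs span $\mathcal A_2(\pi)$, and there is a surjection
$$\mathrm{pr}:\mathcal A_2(\pi)\otimes\mathbb C\to\mathscr A_\Theta^{\rm odd}(\operatorname{Ker}\varepsilon)$$
that sends $\Theta(a,b,c)$ to the average of $[\bar a\bar b\bar c]$ under inversion.

**Corollary 4.3.** *The invariant $\widehat Z_\Theta^{\rm odd}$ vanishes on $\mathcal F_3$, and $\widehat Z_\Theta^{\rm odd}\psi_2=\pm2\,\mathrm{pr}$. The canonical surjection $\varphi\mapsto\varphi\circ\widehat Z_\Theta^{\rm odd}$ from $\mathscr A_\Theta^{\rm odd}(\operatorname{Ker}\varepsilon)^*$ to the span of the $\Theta$-invariants is an isomorphism.*

*Proof.* Take $w=\varphi\circ\mathrm{pr}$, with complex coefficients. Cutting an edge of a theta graph contributes zero, since $\sum_g\bar g=0$. Cutting the bridge of a dumbbell leaves an unmarked cycle. So $D'W_0=0$, and $Z(W_0;\omega)$ is an invariant.

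For $g\ne1$, the form $\omega(x,gx)$ is closed on $\tilde M$, and hence exact. By subtracting an antisymmetric exact form supported near the submanifolds $\{(x,gx)\}$ of $X_M$, we can make all these restrictions zero. The operation (2.1) keeps them zero.

Then the dumbbell integrals vanish, and $\Omega=\sum_g\omega(x,gy)\bar g$ is a form of the required kind. Formula (2.2) gives
$$Z(W_0;\omega)=\pm\tfrac1{12}\,\varphi\Big(\int[\Omega^3]\Big).$$
Since $h(\tau_I)$ is independent of $I$, Section 3.3 proves the first two claims. Thus the values of $\widehat Z_\Theta^{\rm odd}$ span its target, which proves the third. ∎

## 5. Hyperbolic manifolds

### 5.1 An obstruction theory

Fix an even $n$. Let $\mathcal M(k)$ be the span of decorated graphs with $n$ trivalent vertices and $k$ numbered legs, modulo AS and IHX. Each leg is attached to a trivalent vertex, and gauge changes are allowed only at trivalent vertices. The group $\Pi_k=\pi^k\rtimes S_k$ acts by gauge changes at the free ends and by renumbering.

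Let $\Gamma^{a,b,g}\in\mathcal M(k-2)$ be obtained by joining leg $a$ to leg $b$ through the label $g$. These gluings are equivariant, disjoint gluings commute, and $\Gamma^{a,b,g}=\Gamma^{b,a,g^{-1}}$.

A *target* is a sequence of $\Pi_k$-modules $\mathcal N(k)$ with gluings that obey the same rules, together with equivariant maps $\mathcal M(k)\to\mathcal N(k)$ that commute with gluing.

**Proposition 5.1.** *Suppose that $H_{k+1}(\Pi_k;\mathcal N(k)\otimes\mathrm{sgn})=0$ for all even $k\ge2$. Then every weight system that factors through $\mathcal N(0)$ is integrable.*

*Proof.* Start with the given functional $w_0$ on $\mathcal N(0)$. For even $k$ we construct equivariant maps $w_k:\mathcal N(k)\otimes\mathrm{sgn}\to\Omega^k(\tilde N^k)$ such that
$$dw_k(\Gamma)=\sum_{a<b}\sum_{g\in\pi}(-1)^{a+b}\,\kappa(y_a,gy_b)\wedge w_{k-2}(\Gamma^{a,b,g}).\tag{5.1}$$
The last factor is a form in the variables other than $y_a,y_b$.

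The right side is locally finite and equivariant. It is also closed. Indeed, on substituting (5.1) for $dw_{k-2}$, each double gluing appears in both orders, and the two terms cancel because $\kappa$ has odd degree.

Since $\tilde N^k$ is contractible, $\Omega^*(\tilde N^k)$ is a resolution of $\mathbb R$. By a partition of unity, its terms are summands of coinduced $\pi^k$-modules, so they are injective. The obstruction to solving (5.1) therefore lies in
$$\mathrm{Ext}^{k+1}_{\mathbb Q\Pi_k}(\mathcal N(k)\otimes\mathrm{sgn},\mathbb R)=\mathrm{Hom}\big(H_{k+1}(\Pi_k;\mathcal N(k)\otimes\mathrm{sgn}),\mathbb R\big)=0 .$$

Now let $P$ range over *partial* pairings of the $3n$ half-edges. The $k$ unpaired half-edges are the legs of $\Gamma_P$, and we list them last when defining $\epsilon(P)$. Put
$$W=\frac1{n!\,6^n}\sum_P\epsilon(P)\,s_P\,w_k(\Gamma_P),$$
where the variable of each leg is set equal to the position of its vertex. This is an extension of $w$. Equation (5.1) says that $dW=0$, and IHX gives $\partial W=0$ as in Section 2.3. Apply Proposition 3.1. ∎

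**Lemma 5.2.** *Suppose that $\mathcal N(k)=\bigoplus_t\mathcal N_t$ and that $\Pi_k$ permutes the summands. Let $L_t$ be the stabilizer of $t$ in $\pi^k$. The homology in Proposition 5.1 vanishes if each nonzero summand satisfies one of these conditions:*

* **(i)** *$L_t$ has rational homological dimension at most $k$;*
* **(ii)** *some $z\in\Pi_k$ lying over an odd permutation commutes with $L_t$ and acts as the identity on $\mathcal N_t$.*

*Proof.* By Shapiro's lemma, the homology is a sum of coinvariants of finite groups acting on the spaces $H_{k+1}(L_t;\mathcal N_t\otimes\mathrm{sgn})$. In case (i) this space is zero. In case (ii), $z$ acts on it by $-1$. ∎

### 5.2 Proof of Theorem B(1)

Let $\mathcal S(k)$ be spanned by the isomorphism classes of compact oriented surfaces with the following data:

* $k$ numbered boundary intervals, called marks;
* a principal $\pi$-bundle, trivialized over the marks;
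* an integer on each component.

We allow an unmarked boundary circle with trivial holonomy to be capped off, increasing the integer by one. This loses no information. Gluing attaches a band, and the integers add when components merge. Thickening, with all integers zero, makes $\mathcal S$ a target.

We modify this target by a diagrammatic version of the passage from $\mathfrak{gl}$ to $\mathfrak{sl}$. Take an annulus with trivial bundle, one mark on each boundary circle, and integer $-1$. Let $p_a$ be the operation of gluing this annulus to mark $a$. The following facts are immediate from the surfaces.

* The $p_a$ are commuting idempotents.
* The image of $p_a$ is spanned by the surfaces in which $a$ is the only mark on a circle with trivial holonomy.
* $(p_a\Sigma)^{a,b,g}=(p_b\Sigma)^{a,b,g}$.
* $p_a\theta(\Gamma)=0$, because the two cyclic orders at the vertex of leg $a$ give the same surface after applying $p_a$.

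Put $\mathcal N(k)=\mathcal S(k)/\sum_a\operatorname{im}p_a$, with the gluing $\Sigma\mapsto((1-p_a)\Sigma)^{a,b,g}$. By these facts, $\mathcal N$ is a target, and $\mathcal N(0)=\mathcal S(0)$. It has a basis permuted by $\Pi_k$: the surfaces in which no circle with trivial holonomy has exactly one mark.

Apply Lemma 5.2 to this basis. An element of $L_\Sigma$ preserves the holonomy of each boundary arc between consecutive marks. So its coordinates on a boundary circle are determined by any one of them, and that one centralizes the holonomy of the circle. Thus $L_\Sigma$ embeds in a product of centralizers, one for each marked circle.

In $\pi$, nontrivial elements have centralizer $\mathbb Z$, and $\pi$ itself has dimension 3. Hence (i) holds unless some circle with trivial holonomy has exactly two marks $a,b$.

In that case, act by $\pi^k$ to make both arcs of the circle trivial. Then $g_a=g_b$ on $L_\Sigma$, so the transposition $(ab)$ commutes with $L_\Sigma$. A half rotation of a collar of the circle shows that $(ab)$ fixes $\Sigma$. So (ii) holds, and Proposition 5.1 applies. ∎

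### 5.3 Proof of Theorem B(2)

We use two known results.

First, a nontrivial finitely generated free subgroup $H\le\pi$ has finite index in its normalizer. Indeed, by tameness and the covering theorem, a finitely generated subgroup is geometrically finite or a virtual fibre group [AFW, Chapter 4]. A free group is not a closed surface group, so $\mathbb H^3/H$ has a compact convex core. The normalizer modulo $H$ acts properly on this core, and so is finite.

Second, connected undecorated diagrams with one leg are zero, and those with two legs are invariant under exchanging the legs. This is due to Vogel [V, §4].

Let $\mathcal N(k)$ be the quotient of $\mathcal M(k)$ by the graphs that have a non-free holonomy group. Gluing only enlarges holonomy groups, and subgroups of free groups are free. So $\mathcal N$ is a target.

Define the *type* of a graph to consist of the sets $H_{ab}\subset\pi$ of holonomies of paths from leg $a$ to leg $b$. These sets also record which legs share a component. AS and IHX preserve the type, so $\mathcal N(k)$ splits by type. The group $L_t$ is a product over the components that have legs.

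Consider a component with $j$ legs. After acting by $\pi^k$, all its sets $H_{ab}$ equal one subgroup $H$. Its factor in $L_t$ is
$$\{(g_a)\in\pi^j:\ g_aHg_b^{-1}=H\text{ for all }a,b\}.$$
If $H\ne1$, this contains $H^j$ with finite index, so it has dimension $j$. If $H=1$, it is the diagonal copy of $\pi$, of dimension 3.

So (i) can fail only when some component has $H=1$ and $j\le2$. If $j=1$, the summand is zero by Vogel's result. If $j=2$, the transposition of the two legs satisfies (ii). ∎

### 5.4 Proof of Theorem B(3)

By IHX, theta graphs span $\mathcal A_2(\pi)$. The thickening of a theta graph has two terms that are pairs of pants. Send a pair of pants with a bundle to its theta spine, with the planar cyclic orders, and send all other surfaces to zero. This is well defined because the theta spine is unique up to isotopy. The composite with $\theta$ is multiplication by 2. So $\theta$ is injective in degree 2, and part (1) shows that $\psi_2$ is injective.

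The holonomy groups of a graph with $n$ vertices have at most $r=n/2+1$ generators. By [KaW, Theorem 1], an $r$-generated group of isometries of $\mathbb H^3$ is free unless it contains a nontrivial element whose translation length is below a constant depending only on $r$. So when the injectivity radius is large, all these groups are free, and part (2) applies to every weight system. ∎

## 6. Relations from spheres and tori

We now prove Theorem C. By geometrization, $N$ is reducible, or it is irreducible and $\pi$ contains $\mathbb Z^2$. Also, $\pi$ is residually finite [AFW].

It is well known that $N$ then has a finite cover $N'$ containing a nonseparating sphere or a nonseparating incompressible torus, respectively. We recall why. An aspherical Seifert manifold is covered by a circle bundle over a surface of positive genus. In the remaining cases $N$ contains an embedded essential sphere or torus, and its fundamental group is separable (see [LN] for tori). If the surface separates, choose a finite quotient of $\pi$ in which its group is a proper subgroup of the images of both sides. In the corresponding regular cover, every vertex of the dual graph has valence at least 2, so some lift does not separate.

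Put $\pi'=\pi_1N'$. Given $\rho:\pi'\to U(r)$ with finite image, let
$$\mathfrak g=\mathrm{Ind}_{\pi'}^\pi\mathfrak u(r)=\bigoplus_{\pi/\pi'}\mathfrak u(r),$$
with its positive definite invariant form. Placing the bracket at the vertices and the action of the labels on the edges defines a weight system $w$ of degree $n$.

This is a surface weight system. By the usual formula for $\mathfrak{gl}_r$ [BN], a surface is assigned, up to an overall sign, the sum over its lifts to $N'$ of the product of the traces of $\rho$ on its boundary circles. Moreover, $w$ is **bounded** on decorated graphs, because $\pi$ acts through a finite group.

Assume for a contradiction that $w=\lambda\psi_n$. For a ribbon graph $\Gamma\subset N$ with $n-2$ vertices, let $\Lambda(\Gamma)$ be the value of $\lambda$ on the bracket of its Y-link.

### 6.1 Two facts from clasper calculus

The theorem that $\psi_n$ is well defined and onto is stated in [GL] for closed manifolds. It rests on the moves of [GGP, §4], which hold in any compact 3-manifold. Modulo brackets with more components, these moves give AS, IHX and invariance under homotopy of edges. They also allow each leaf to be cut into small loops along a null-homotopy. This expresses a null bracket as the sum of all pairings of its leaves, weighted by their equivariant linking numbers.

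All these moves take place near the Y-link and the homotopies involved. So the theorem holds in a handlebody as well, naturally under embeddings in $N$.

**Lemma 6.1.** *Let $V$ be a handlebody. Let $\xi$ be a combination of ribbon graphs in $V$ that is zero in $\mathcal A_{n-2}(\pi_1V)$. Then $\Lambda(j\xi)$ is bounded as $j$ ranges over the orientation-preserving embeddings $V\to N$.*

*Proof.* The bracket of $\xi$ lies in $\mathcal F_{n-1}(V)=\mathcal F_n(V)$. So it equals $\psi_n(y)$ modulo $\mathcal F_{n+1}(V)$, for a fixed finite combination $y$. Then $\Lambda(j\xi)=w(j_*y)$, and $w$ is bounded. ∎

Thus any fixed IHX move, change of ribbon structure, or crossing change preserves $\Lambda$ up to the AS sign and a bounded error. For crossing changes we also need the exact error.

**Lemma 6.2.** *A crossing change between two distinct oriented edges changes $\Lambda$ by $\pm w(\Gamma^+)$. Here $\Gamma^+$ is $\Gamma$ with a short new edge joining the two strands. The sign is the sign of the crossing change, up to a fixed convention.*

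*Proof.* The change is surgery on a basic clasper whose leaves are meridians of the two strands. In the Y-link, such a strand ends in a leaf $l$, which is Hopf linked with a leaf $l'$. The meridian of the strand bounds a punctured torus around $l$. By Habiro's move 10 [Ha], we may replace this meridian by a trivalent vertex whose two leaves are a meridian $\mu$ and a longitude $\ell$ of $l$.

Doing this at both ends gives two new null Y-graphs $Y_1,Y_2$, joined by a Hopf pair. Surgery on only one of them does nothing. So if $G$ is the Y-link of $\Gamma$, the bracket changes by exactly $[N,G\cup Y_1\cup Y_2]$.

Now pair the leaves. Pairing $\mu$ with $\ell$ gives a loop with trivial label, which vanishes by AS. The only other possibility pairs $l$ with $\mu$ and $\ell$ with $l'$. This inserts the new vertex in the edge, so the resulting graph is $\Gamma^+$. ∎

In both arguments below, one edge runs $k$ times around a loop $\zeta$, inside a very thin tube. The rest of the graph goes through a sequence of moves that does not depend on $k$. Each passage through the tube consists of $k$ crossing changes. By Lemma 6.1, all other moves together contribute $O(1)$ as $k\to\infty$.

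### 6.2 Spheres

Take $N'$ regular, with a nonseparating lift $S'$ of a sphere $S\subset N$. Take $\rho$ trivial of rank 2. On a connected graph, $w$ is zero unless the holonomy lies in $\pi'$. In that case it is $[\pi:\pi']$ times the $\mathfrak u(2)$ weight.

Choose $\zeta\in\pi'$ with $\zeta\cdot S'=1$. Take a theta graph that lies in a small ball, except for one edge that runs along $\zeta^k$. Insert $(n-4)/2$ bigons with trivial labels in a second edge. Push the third edge out to $S$ along a path whose lift ends on $S'$, sweep it once around $S$, and bring it back.

The graph returns to its original position, so the total change of $\Lambda$ is zero. A crossing with the first edge has nonzero weight exactly when it lifts to an intersection of $\zeta$ with $S'$. Each such crossing gives a tetrahedron with bigons, of the same nonzero weight $c$. Hence $\pm kc+O(1)=0$, a contradiction.

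### 6.3 Tori

**The representation.** Let $a,b_0$ be a basis for the group of a nonseparating torus in $N'$. Choose a finite quotient $G_1$ of $\pi'$ in which $a$ has order $m\ge3$. Choose a finite quotient $G_2$, mapping onto $G_1$, in which $a$ has order greater than $2m+2$. Put
$$b=a^mb_0^{|G_2|},\qquad \rho=\mathbb C\oplus\mathbb C[G_1]\oplus\mathbb C[G_2].$$
Then $\operatorname{tr}\rho(a)=1$ and $\operatorname{tr}\rho(b)=1+|G_1|$. The eight elements $a^{\pm1}$, $b^{\pm1}$, $a^{\pm1}b^{\pm1}$ are distinct in $G_2$.

Let $t:[0,1]^2\to N'$ be a torus with sides $a$ and $b$. Its rational homology class is nonzero, so some $\zeta\in\pi'$ has $\zeta\cdot t\ne0$ in $N'$. After passing to a power, we may assume that $\zeta$ acts trivially on $\mathfrak g$.

Project to $N$ and put $\zeta$ in general position. Each intersection point $p$ of $\zeta$ with $t$ has a sign $\epsilon_p$. Let $g_p\in\pi$ be the loop that goes to $p$ in the square and returns along $\zeta$. Put $\nu=\sum_p\epsilon_pg_p$. The terms with $g_p\in\pi'$ have total coefficient $\zeta\cdot t$, computed in $N'$.

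**A nonzero operator.** A bigon with labels $1$ and $g$ acts on $\mathfrak g$ by
$$R_g=\sum_i\mathrm{ad}(e_i)\,\mathrm{ad}(ge_i),$$
where $(e_i)$ is an orthonormal basis. This operator preserves each summand of $\mathfrak g$, and its transpose is $R_{g^{-1}}$. Its image lies in $[\mathfrak g,\mathfrak g]$, on which $R_1$ is a nonzero scalar. We claim that for either sign,
$$E\nu\neq0,\qquad\text{where }E=R_bR_a\pm R_aR_b .\tag{6.1}$$

Complexify the summand belonging to the identity coset, and write $g$ for $\rho(g)$. On this summand, for $g\in\pi'$,
$$-R_g(Y)=\operatorname{tr}(g)\,g^{-1}Y+\operatorname{tr}(g^{-1})\,Yg-\operatorname{tr}(gY)\,g^{-1}-\operatorname{tr}(g^{-1}Y)\,g .$$
Let $X$ be the projection onto the first summand $\mathbb C$ of $\rho$. The component of $\nu X$ in the identity summand is $(\zeta\cdot t)X$.

The matrix $X$ and the eight group elements above are linearly independent. We have
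$$-R_aX=2\operatorname{tr}(a)X-a-a^{-1}.$$
So the coefficient of $ab$ in $R_bR_aX$ is $-\operatorname{tr}(b)$. Likewise, its coefficient in $R_aR_bX$ is $-\operatorname{tr}(a)$. These have different absolute values, which proves (6.1). The calculation is unchanged if $a$ or $b$ is inverted in any factor, so orientation conventions will not matter below.

**The relation.** Fix $g,c,d\in\pi$ and put $Q=gR_cR_d$. Let $U_k$ be the one-legged graph that consists of a chain representing $R_1^{(n-10)/2}Q$, ending in a loop along $\zeta^k$. Let $T_a$ and $T_b$ be loops along $a$ and $b$, each with a short stem. Join $T_a$, $T_b$ and $U_k$ at one trivalent vertex. The resulting graph $Y_k$ has $n-2$ vertices. We compute $\Lambda(Y_k)$ in two ways.

Apply IHX to the stem of $T_b$. This gives
$$\Lambda(Y_k)=\Lambda(C^+_k)-\Lambda(C_k^-)+O(1),$$
where $T_a$ and $U_k$ are attached next to each other on the loop $b$, in the two possible orders.

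Since $a$ and $b$ commute, $C_k^+$ is homotopic to $C_k^-$. Slide the foot of $T_a$ around the loop $b$, while its own loop sweeps out the torus $t$. Make this homotopy generic. It passes through the tube around $\zeta$ once for each point $p$.

The graph that Lemma 6.2 assigns to any of the $k$ crossings at $p$ is a closed chain. In order, it consists of the new edge, the loop $a$, the loop $b$, the chain of $U_k$, and the loop $\zeta^k$. Each of the three loops is now a bigon. Trivialize the bundle over the square. Since $\zeta$ acts trivially, the weight of this graph is a fixed nonzero multiple of $\operatorname{tr}(QR_bR_ag_p)$. Hence, for a constant $C\ne0$,
$$\Lambda(Y_k)=\pm Ck\operatorname{tr}(QR_bR_a\nu)+O(1).$$

Exchanging the roles of $a$ and $b$ gives, with the same constant,
$$\Lambda(Y_k)=\pm Ck\operatorname{tr}(QR_aR_b\nu)+O(1).$$
The signs do not depend on $g,c,d$. Letting $k\to\infty$, we find that one of the two operators $E$ satisfies $\operatorname{tr}(QE\nu)=0$ for all $Q=gR_cR_d$.

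The transpose $(E\nu)^T$ is a linear combination of such operators $Q$. So $\operatorname{tr}\big((E\nu)^TE\nu\big)=0$, and positive definiteness forces $E\nu=0$. This contradicts (6.1) and proves Theorem C. ∎

Corollary D follows from Theorems A, B(1) and C.

## References

* [AFW] M. Aschenbrenner, S. Friedl, H. Wilton, *3-manifold groups*, EMS, 2015.
* [AS] S. Axelrod, I. M. Singer, Chern–Simons perturbation theory II, *J. Differential Geom.* 39 (1994).
* [BN] D. Bar-Natan, On the Vassiliev knot invariants, *Topology* 34 (1995).
* [BC] R. Bott, A. Cattaneo, Integral invariants of 3-manifolds I, II, *J. Differential Geom.* 48 (1998) and 53 (1999).
* [CW] R. Campos, T. Willwacher, A model for configuration spaces of points, *Algebr. Geom. Topol.* 23 (2023).
* [CM] A. Cattaneo, P. Mnev, Remarks on Chern–Simons invariants, *Comm. Math. Phys.* 293 (2010).
* [GGP] S. Garoufalidis, M. Goussarov, M. Polyak, Calculus of clovers and finite type invariants of 3-manifolds, *Geom. Topol.* 5 (2001), 75–108.
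* [GK] S. Garoufalidis, A. Kricker, A rational noncommutative invariant of boundary links, *Geom. Topol.* 8 (2004), 115–204.
* [GL] S. Garoufalidis, J. Levine, Homology surgery and invariants of 3-manifolds, *Geom. Topol.* 5 (2001), 551–578.
* [Ha] K. Habiro, Claspers and finite type invariants of links, *Geom. Topol.* 4 (2000), 1–83.
* [KL] E. Kalfagianni, X.-S. Lin, The HOMFLY polynomial for links in rational homology 3-spheres, *Topology* 38 (1999).
* [KaW] I. Kapovich, R. Weidmann, Nielsen methods and groups acting on hyperbolic spaces, *Geom. Dedicata* 98 (2003).
* [KM] R. Kirby, P. Melvin, Canonical framings for 3-manifolds, *Turkish J. Math.* 23 (1999).
* [KW] H. Kodani, T. Watanabe, Theta-invariants of $\mathbb Z\pi$-homology equivalences to spherical 3-manifolds, arXiv:2507.12121.
* [Ko] M. Kontsevich, Feynman diagrams and low-dimensional topology, *First European Congress of Mathematics*, Vol. II, Birkhäuser, 1994.
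* [KT] G. Kuperberg, D. Thurston, Perturbative 3-manifold invariants by cut-and-paste topology, arXiv:math/9912167.
* [Le] T. Q. T. Le, An invariant of integral homology 3-spheres which is universal for all finite type invariants, *Amer. Math. Soc. Transl. Ser. 2* 179 (1997).
* [L1] C. Lescop, Invariants of links and 3-manifolds from graph configurations, arXiv:2001.09929.
* [L2] C. Lescop, A universal equivariant finite type knot invariant defined from configuration space integrals, arXiv:1306.1705.
* [LN] D. Long, G. Niblo, Subgroup separability and 3-manifold groups, *Math. Z.* 207 (1991).
* [V] P. Vogel, Algebraic structures on modules of diagrams, *J. Pure Appl. Algebra* 215 (2011).
* [W] T. Watanabe, Garoufalidis–Levine's finite type invariants for $\mathbb Z\pi$-homology equivalences from 3-manifolds to the 3-torus, arXiv:1608.08462.
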